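\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\OO{\mathcal{O}}
\newcommand\WW{\mathcal{W}}
\newcommand\eps{\varepsilon}
\newcommand\form[1]{\langle #1\rangle}
\DeclareMathOperator\Homeo{Homeo}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\wt{wt}
\DeclareMathOperator\wind{wind}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Branching chain groups]{Branching chain groups and the Boone--Higman
theorem for left--orderable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group embeds in a finitely presented simple
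left--orderable group if and only if it is left--orderable and has solvable word
problem. The order is not assumed to be computable, and every left--order extends
to the simple group. As a corollary, there is a finitely presented simple group of
homeomorphisms of the line which admits no computable left--order. These results
also answer two questions of Darbinyan and Steenbock. The simple groups are
analogues of the chain groups of Kim, Koberda and Lodha, with the line replaced by
an oriented $\R$--tree.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the finitely generated subgroups of finitely presented simple
groups of homeomorphisms of the line.

A \emph{left--order} on a group is a total order that is invariant under left
multiplication. A countable group is left--orderable exactly when it embeds in
$\Homeo^+(\R)$; see~\cite{DNR}. A left--order on a finitely generated group is
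\emph{computable} if an algorithm can compare any two words. By Kuznetsov's theorem,
a finitely presented simple group has solvable word problem, and hence so do its
finitely generated subgroups. The Boone--Higman conjecture~\cite{BH,BBMZ} is the
converse statement. We prove this converse within the class of left--orderable
groups.

\subsection{Main results}

\begin{thm}\label{thm:main}
For a finitely generated group $G$, the following are equivalent.
\begin{enumerate}
\item The group $G$ is left--orderable and has solvable word problem.
\item The group $G$ embeds in a finitely presented simple left--orderable group
$\Gamma$.
\end{enumerate}
Moreover, $\Gamma$ can be chosen so that every left--order on $G$ extends to
$\Gamma$.
\end{thm}

In dynamical terms, we have the following.

\begin{cor}\label{cor:line}
Every finitely generated subgroup of $\Homeo^+(\R)$ with solvable word problem is
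isomorphic to a subgroup of a finitely presented simple subgroup of $\Homeo^+(\R)$.
\end{cor}

This applies, for example, to braid groups and to finitely generated torsion--free
one--relator groups. It also applies to the groups of Darbinyan~\cite{Darbinyan},
which are finitely generated and left--orderable, have solvable word problem, and
have no computable left--order. Since a computable order restricts to a computable
order on each finitely generated subgroup, we obtain:

\begin{cor}\label{cor:noncomputable}
There is a finitely presented simple left--orderable group in which no left--order
has a recursively enumerable positive cone.
\end{cor}

\subsection{Notes and references}

\subsubsection{Simple overgroups of left--orderable groups}
Bludov and Glass~\cite{BG} embedded every group as in Theorem~\ref{thm:main}(1) in
a simple subgroup of a finitely presented left--orderable group. Kim, Koberda and
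Lodha~\cite{KKL} embedded every finitely generated left--orderable group in a chain
group with simple commutator subgroup. The first finitely generated simple
left--orderable groups were found by Hyde and Lodha~\cite{HL1} (see
also~\cite{MBT}), who later found finitely presented ones~\cite{HL2}.

Darbinyan and Steenbock~\cite{DS} showed that the simple subgroup in the theorem of
Bludov and Glass can be taken finitely generated, provided that $G$ has a
computable left--order. They asked whether this proviso can be dropped, and whether
a finitely generated simple left--orderable group can have solvable word problem
but no recursively enumerable positive cone. Theorem~\ref{thm:main} and
Corollary~\ref{cor:noncomputable} answer both questions, with a simple group that
is itself finitely presented.

A proof of the Boone--Higman conjecture for abstract groups, and of a version with
overgroups of type $F_\infty$, was recently announced in~\cite{OAI1,OAI2}. The
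announced statements do not address orderability, and we make no use of them.

\subsubsection{Chains and trees}
Our construction resembles that of~\cite{KKL}. There, a group is generated by
pieces whose supports overlap in a chain, and the overlaps produce Thompson's group
$F$. An arbitrary group is planted in one piece, and commutators then absorb it into
a simple subgroup.

We use a chain with two pieces, which act on an oriented $\R$--tree $X$ and overlap
along a segment. A group $L\ge G$ permutes the directions at each branch point. The
order on $L$ is needed only to order $X$, and never to compute in $\Gamma$. This is
why it may be non--computable. The proof has three parts.

First, we add two generating subgroups, called \emph{encoders}, which make the two
pieces and their overlap finitely generated (Section~\ref{sec:tree}). Next, we show
that $\Gamma$ is finitely presented relative to the two pieces
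(Section~\ref{sec:presentation}). Finally, a Higman embedding inside $L$ forces the
relations of the pieces (Section~\ref{sec:fp}). This last step is self--referential,
since the pieces contain $L$. We resolve the circularity with a length--reducing
algorithm and Kleene's recursion theorem (Section~\ref{sec:word}).

Several ingredients are adapted from earlier work. The order on $X$ is a variant of
that of Dicks and \v{S}uni\'c~\cite{DicksSunic}. The encoders follow the wreath
product embeddings of Neumann--Neumann~\cite{NN} and Hall~\cite{Hall}. The
algorithm imitates the contraction argument for spinal groups~\cite{BGS}.
Lemma~\ref{lem:central} is a form of Higman's rope trick~\cite{Higman}, and
Lemma~\ref{lem:factor} uses the infinite repetition trick of Mather~\cite{Mather}.
Related simple groups acting on dendrites appear in~\cite{DMW}.

\section{Preliminaries}

Actions are on the left, and $[x,y]=xyx^{-1}y^{-1}$.

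\subsection{Thompson's group}
Let $F$ be the group of piecewise linear increasing homeomorphisms of $\R$ that
have finitely many dyadic breakpoints, have powers of two as slopes, and are
integer translations near $\pm\infty$. It is finitely generated, and $F'$ consists
of its compactly supported elements. The reflection $\rho(q)=-q$ normalizes $F$. For
a compact interval $I$ with dyadic endpoints (a \emph{dyadic interval}), let $F_I$
be the subgroup supported in $I$. We use the following standard facts~\cite{CFP}.

\begin{itemize}
\item The group $F_I$ is two--generated. If $I$ lies in the interior of $J$, then
$F_I\le F_J'$. If the interiors of $I$ and $J$ meet, then
$F_{I\cup J}=\form{F_I,F_J}$.
\item Let $I_0$ be a compact interval in the interior of $I$. Then $F_I$ can move
$I_0$ into any open subinterval of $I$. If $f\in F$ maps $I_0$ into the interior of
$I$, then $f$ agrees on $I_0$ with an element of $F_I$.
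\item An element of $F$ that fixes an irrational point is the identity near it.
\end{itemize}

Throughout, $\alpha=\sqrt2$, $\xi=\sqrt3$ and $\OO=F\alpha$. The sets $\OO$, $-\OO$,
$F\xi$, $-F\xi$ and $\Z[1/2]$ are pairwise disjoint $F'$--orbits. We write
$F_{>\alpha}$ for the union of the groups $F_I$ with $I\subset(\alpha,\infty)$. This
group is perfect.

\subsection{Embedding theorems}
We need two results from the literature.

\begin{thm}[Olshanskii--Sapir~\cite{OS}]\label{thm:OS}
Every finitely generated group with solvable word problem is an undistorted
subgroup of a finitely presented group with solvable word problem.
\end{thm}

\begin{thm}[Rips~\cite{Rips}, Haglund--Wise~{\cite[\S10]{HW}}]\label{thm:Rips}
Every finitely presented group is the quotient, by a finitely generated normal
subgroup, of a finitely presented group that virtually embeds in a right-angled
Artin group.
\end{thm}

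Let $\Phi$ be a free group of rank five, and let $(R_e)_{e\ge0}$ be a standard
numbering of its recursively enumerable subsets. Write $R_{e,n}$ for the finite set
enumerated into $R_e$ in the first $n$ steps. Define
\[
D=\form{\Phi,\tau,\mu,\kappa\mid
[\kappa,\ \mu^e\tau^n r\,\tau^{-n}\mu^{-e}]=1\text{ for }e,n\ge0,\ r\in R_{e,n}}.
\]
This is an HNN extension of the free group $\Phi*\form{\tau}*\form{\mu}$. The
associated subgroup is the free product of the groups
$\mu^e\tau^n\form{R_{e,n}}\tau^{-n}\mu^{-e}$, which lie in distinct free factors of
the normal closure of $\Phi$. Membership in it is therefore decidable, and $D$ has
solvable word problem by Britton's lemma.

\begin{lem}\label{lem:K}
There are a finitely presented left--orderable group $K$ with solvable word problem,
an infinite subgroup $E\le K$ with decidable membership, a computable homomorphism
$\pi\colon E\to D$ and an integer $C_0$, such that $\ker\pi$ is finitely generated,
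$\pi(E)$ has finite index in $D$, and $|\pi(h)|_D\le C_0|h|_K$ for all $h\in E$.
\end{lem}

\begin{proof}
Embed $D$ in a group $K_0$ as in Theorem~\ref{thm:OS}, and apply
Theorem~\ref{thm:Rips} to $K_0$. Let $K$ be the finite index subgroup that embeds in
a right-angled Artin group. It is left--orderable and has solvable word problem. Let
$E$ be the preimage of $D$ under $K\to K_0$, and let $\pi$ be the restriction of
this map. The inequality holds since $D$ is undistorted. Together with the word
problem of $K_0$, it allows one to decide membership in $E$ and to compute $\pi$.
\end{proof}

\subsection{The branching group}
Let $P=\form{p_1,p_2,p_3\mid p_1^2=p_2^3=p_3^7=p_1p_2p_3}$. This group is perfect
and left--orderable~\cite{Bergman}. The element $z=p_1p_2p_3$ is central of infinite
order, and $P/\form z$ is the $(2,3,7)$ triangle group. So one can decide whether a
word is a power of $z$, and if so, which power.

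From now on, $G$ is a finitely generated left--orderable group with solvable word
problem.

\begin{lem}\label{lem:L}
There is a group $L\ge G\times K$ with solvable word problem, generated by finitely
many copies $P_1=P,P_2,\ldots,P_n$ of $P$, with the following properties.
\begin{enumerate}
\item Every left--order on $G$ extends to $L$.
\item Membership in $E$ is decidable, and $E$ lies in the kernel of a retraction
$L\to P$.
\item Let $\|\ell\|$ be the least number of elements of $\bigcup_jP_j$ with product
$\ell$. Then $|\pi(h)|_D\le C_0\|h\|$ for all $h\in E$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $H=G\times K$. For a generator $h$ of $G$ or of $K$, let $h^+\colon\Z\to H$ be
equal to $h$ on the non-negative integers and trivial elsewhere. Let
$H_1\le H^{\Z}\rtimes\Z$ be generated by the shift and these functions. All
functions in $H_1$ are constant near $\pm\infty$, so $H_1$ has solvable word
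problem. The commutator of $h^+$ with the shift is supported at $0$, and so we may
regard $H$ as a subgroup of $H_1'$.

In the restricted wreath product $H_1\wr P$, identify $H_1$ with the coordinate
$1\in P$. Let $L$ be generated by $P$ and the groups $sPs^{-1}$, where $s$ runs over
the generators of $H_1$. For $p\ne1$, the element $[s,p]\in L$ equals $s$ at $1$ and
$s^{-1}$ at $p$, and is trivial elsewhere. So for $x,y\in H_1$ and distinct
$p,p'\ne1$, the group $L$ contains functions supported in $\{1,p\}$ and $\{1,p'\}$
with values $x$ and $y$ at $1$. Their commutator is $[x,y]$. Hence
$H\le H_1'\le L$.

Lexicographic orders give (1), and (2) is clear from the construction. An element of
$sPs^{-1}$ contributes at most one generator of $H_1$ to each coordinate. Thus
$|h|_K\le\|h\|$ for $h\in K$, which gives (3).
\end{proof}

A \emph{cell} in $L$ is a singleton, a coset $\ell E$, or a \emph{ray}
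$\ell\{z^n\mid n\ge0\}$.

\begin{lem}\label{lem:cells}
A coset $\ell E$ meets a ray in at most one point. Given finitely many cells, one
can compute a finite set $T\subset L$ such that each point of their union lies in
exactly the same cells as some point of $T$.
\end{lem}

\begin{proof}
The retraction to $P$ is constant on $\ell E$ and injective on rays. This proves the
first assertion and makes the intersection computable. Two rays are disjoint or have
finite symmetric difference, and the retraction allows one to decide which. Let
$T_0$ consist of the singletons, the intersections of cosets with rays, and these
finite symmetric differences. Outside $T_0$, two points of one cell lie in the same
cells. Obtain $T$ by adding to $T_0$ one further point of each infinite cell.
\end{proof}

\section{A chain of groups acting on a tree}\label{sec:tree}

\subsection{The tree}
Let $X$ be the set of sequences
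\[
q_0\,g_1\,q_1\cdots g_m\,q_m\qquad(m\ge0)
\]
with $q_0\in\R$, with $q_i>\alpha$ and $g_i\in L\setminus\{1\}$ for $i\ge1$, and
with $q_0,\ldots,q_{m-1}\in\OO\cup-\OO$. This is an $\R$--tree. It is obtained from
the \emph{line} $\R$, where $m=0$, by repeatedly attaching copies of
$(\alpha,\infty)$.

A point lies \emph{over} $J\subset\R$ if $q_0\in J$. Let $U_v$ be the set of points
over $(v,\infty)$, and put $U=U_\alpha$. A point is a \emph{forward vertex} if
$q_m\in\OO$ and a \emph{backward vertex} if $q_m\in-\OO$. At a vertex $v$ there is a
\emph{side branch} $vgU$ for each $g\ne1$, which we identify with $U$.

The \emph{depth} of a point is the number of $i<m$ with $q_i\in-\OO$. Its
\emph{height} is the largest $j\le m$ such that $q_0,\ldots,q_{j-1}\in\OO$. Let
$X_k$ be the subtree of points of depth at most $k$, with $X_{-1}=\varnothing$.

Orient $X$ so that the last coordinate increases at even depth and decreases at odd
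depth. The \emph{bundle} at a vertex consists of its side branches, labelled by
$L\setminus\{1\}$, and one more direction, labelled $1$. This is the direction in
which $q_m$ increases at a forward vertex, and decreases at a backward vertex. Thus
the directions in a bundle are all upward or all downward, and the one remaining
direction at the vertex has the opposite orientation.

A \emph{cusp} of an arc is an interior vertex at which both directions of the arc
lie in the bundle. A compact arc has finitely many cusps, and is monotone between
them. We call a permutation of $X$ \emph{regular} if it maps each compact arc
homeomorphically onto an arc, preserves the orientation, and multiplies the two
labels at each cusp on the left by a common element of $L$.

The group $F\rtimes\form\rho$ acts on $X$ by changing $q_0$ only. The elements of
$F$ are regular, and conjugation by $\rho$ preserves regularity.

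For $v\in\OO$, the \emph{cone} at $v$ is the union of $U_v$ and the side branches
at $v$. We identify the cone at $\alpha$ with $L\times U$, by $(1,u)=u$ and
$(g,u)=\alpha gu$. The group $L$ acts regularly on $X$, in the above sense, by
$\ell(g,u)=(\ell g,u)$, fixing all other points. A function
$\psi\colon L\to\Sym(U)$ acts by $(g,u)\mapsto(g,\psi(g)u)$, and
$\ell\psi\ell^{-1}$ is the function $g\mapsto\psi(\ell^{-1}g)$.

A \emph{decoration} is a permutation that fixes the line pointwise and preserves
each side branch attached to it. It may be restricted to any set of vertices of the
line. Its \emph{value} at such a vertex is a function
$L\setminus\{1\}\to\Sym(U)$.

\begin{lem}\label{lem:Fgen}
The groups $fLf^{-1}$, with $f\in F'$ and $f\alpha>\alpha$, generate a group that
contains $F_{>\alpha}$.
\end{lem}

\begin{proof}
The group they generate is normalized by $F_{>\alpha}$. Let $x,y\in F_I$ with
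$I\subset(\alpha,\infty)$, and choose $f$ with $\alpha<f\alpha<\min I$. Take
distinct nontrivial $\ell,\ell'\in fLf^{-1}$. Then $[x,\ell]$ and $[y,\ell']$ lie in
the group. They agree with $x$ and $y$ on $U_{f\alpha}$, and are otherwise supported
on two different side branches. So their commutator is $[x,y]$, and we conclude
because $F_{>\alpha}$ is perfect.
\end{proof}

\subsection{The encoders}\label{ss:encoders}
Fix an integer $e\ge0$. It remains arbitrary until Proposition~\ref{prop:fixed}. We
will define two homomorphisms $\eps^\pm\colon P\to\Sym(X)$. Their definition refers
to words in the following \emph{letters}.
\begin{itemize}
\item The \emph{$F$--letters} are the elements of a finite generating set of $F$
that is closed under inversion and under conjugation by $\rho$.
\item The \emph{$L$--letters} are the elements of $\bigcup_jP_j$.
\item The \emph{encoder letters} are the symbols $\eps^+(p)$ and $\eps^-(p)$ for
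$p\in P$.
\end{itemize}

A \emph{patch} is a family of words $\theta(p)=f\,x(p)\,f^{-1}$, $p\in P$, where $f$
is a word in the $F$--letters that represents an element of $F'$, and one of the
following holds:
\begin{itemize}
\item $x$ is the identification $P\to P_j$ for some $j$, and $f\alpha>\alpha$;
\item $x=\eps^\pm$, and $f(\pm[3/2,2])\subset(\alpha,\infty)$.
\end{itemize}

Make the following choices, independently of $e$. Take dyadic intervals
$I_0\subset J_0\subset(\alpha,\infty)$ and elements $f_1\in F_{>\alpha}$ and
$f_2\in F_{J_0}$, such that the intervals $f_1^nJ_0$ are pairwise disjoint and
$f_2I_0\cap I_0=\varnothing$. Take a patch $\theta_0=f\eps^-f^{-1}$ such that
$f(-[3/2,2])$ lies in the interior of $I_0$. By Lemma~\ref{lem:Fgen}, there is a
finite set $\Theta_0$, consisting of $\theta_0$ and patches of the first kind, such
that the latter generate a group containing $F_{I_0}$, $f_1$ and $f_2$.

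Define a substitution $\varphi$ on the generators of $D$. The five basis elements of
$\Phi$ go to two generators of $F_{I_0}$ and to $\theta_0(p_1)$, $\theta_0(p_2)$,
$\theta_0(p_3)$. Further,
\[
\varphi(\tau)=1,\qquad \varphi(\mu)=f_1,\qquad \varphi(\kappa)=f_1^ef_2f_1^{-e}.
\]
For $h\in E$, let $[h]$ be the image under $\varphi$ of the shortlex least word
representing $\pi(h)$. Let $[z^n]$ be the empty word. The words $[h]$ involve only
$F$--letters and letters $\eps^-(p)$. By Lemma~\ref{lem:L}, one can compute from $e$
an integer $C\ge1$ such that $[h]$ has length at most $C\|h\|$.

Give each $L$--letter weight $3C$, and every other letter weight $1$. The weight
$\wt(w)$ of a word is the sum of the weights of its letters. The weight of
$\theta(p)$ does not depend on $p$.

Effectively list, as $(\ell_i,\Sigma_i,\theta_i)_{i\ge1}$, all triples with
$\ell_i\in L$ of the following two types:
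\begin{itemize}
\item $\Sigma_i=\{z^n\mid n\ge0\}$, and $\theta_i$ is any patch;
\item $\Sigma_i=E$, and $\theta_i\in\Theta_0$.
\end{itemize}
Each $\ell_i$ is given as a product of $n_i$ $L$--letters. For $p\in P$ and
$g\in L$, put
\[
\lambda_i(p)(g)=
\begin{cases}
[h]^{-1}\,\theta_i(p)\,[h]&\text{if }h=\ell_i^{-1}g\in\Sigma_i,\\
1&\text{otherwise,}
\end{cases}
\qquad\quad c_i=\wt(\theta_i)+2Cn_i+C.
\]

Let $d$ be the distance in the Schreier graph of $\OO$ with respect to the
$F$--letters. Its balls are finite and computable. So we can compute points
$v_i\in\OO\cap(\xi,\xi+4^{-i})\subset[3/2,2]$ such that
\begin{equation}\label{eq:far}
d(v_i,\alpha)>c_i,\qquad d(v_i,v_j)>c_i+c_j\quad(i\ne j).
\end{equation}
The points $-v_i$ satisfy the second inequality as well. The \emph{encoders} are the
decorations given by
\begin{equation}\label{eq:encoder}
\eps^\pm(p)\colon\ (\pm v_i)\,g\,u\ \longmapsto\
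(\pm v_i)\,g\,\bigl(\lambda_i(p)(g)\,u\bigr)\qquad(g\ne1,\ u\in U),
\end{equation}
and fixing all other points.

\begin{lem}\label{lem:defined}
Formula \eqref{eq:encoder} defines injective homomorphisms
$\eps^\pm\colon P\to\Sym(X)$, with $\eps^-=\rho\eps^+\rho$. All letters are regular
and preserve depth.
\end{lem}

\begin{proof}
The $F$--letters and $L$--letters are regular and preserve depth. Encoder letters
never change $q_0$. So each value of $\lambda_i(p)$, where defined, is supported in
$U_q$ for some $q>\alpha$.

Suppose that $\eps^\pm$ have been defined on $X_{k-1}$, with the stated properties.
If $(-v_i)gu\in X_k$, then $u\in X_{k-1}$. Hence \eqref{eq:encoder} defines $\eps^-$
on $X_k$.

Now consider $\eps^+(p)$ at a point $v_igu\in X_k$. The word $\lambda_i(p)(g)$ is
empty or has the form $w^{-1}x(p)w$. Here $x(p)$ is a single letter, and $w$ is a
word in $F$--letters and letters $\eps^-(\cdot)$ that does not depend on $p$. The
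word $w$ is already defined on $X_k$ and preserves height. So $x(p)$ is applied to a
point whose height is smaller than that of $v_igu$. Induction on height thus defines
$\eps^+(p)$ on $X_k$. It also shows that $\eps^+(p)$ preserves depth and that
$\eps^+(pp')=\eps^+(p)\eps^+(p')$.

For regularity, cut an arc into its part in the line and at most two parts in side
branches, and apply the same induction to the largest height on the arc. Finally,
$\eps^\pm$ are injective because some $\theta_i$ is a patch of the first kind.
\end{proof}

We now define the groups to be studied. Put
\[
S=\form{F',\eps^+(P),\eps^-(P)},\qquad \Gamma=\form{S,\,L,\,\rho L\rho}.
\]
Both are normalized by $\rho$. Let $S_I$ be the subgroup of $S$ supported over $I$.
For dyadic $q$, let $S_{>q}$ and $S_{<q}$ be the subgroups supported over
$[q,\infty)$ and $(-\infty,q]$, and put
\[
B_q^+=\form{S_{>q},\ fLf^{-1}\mid f\in F',\ f\alpha>q},\qquad
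B_q^-=\rho B_{-q}^+\rho,\qquad A=\bigcup_{q>\alpha}B_q^+.
\]
The groups $B_q^-$ and $B_q^+$ have disjoint supports, and
$fB_q^\pm f^{-1}=B_{fq}^\pm$ for $f\in F'$. The two pieces of our chain are $B_2^-$
and $B_{-2}^+$. Lastly, let $\WW$ be the group generated by all the functions
$\lambda_i(p)\colon L\to\Sym(U)$, acting on the cone at $\alpha$. It is normalized
by $L$.

\subsection{Left--orderability}

\begin{prop}\label{prop:order}
Every left--order on $L$ extends to $\Gamma$.
\end{prop}

\begin{proof}
Let $x\ne y$ be points of $X$ that are not vertices. Travel along the arc from $x$
to $y$. Count $+1$ for each maximal ascending part and $-1$ for each maximal
descending part. At a cusp entered through the label $g$ and left through $g'$,
count $+1$ if $g<g'$ and $-1$ otherwise. The total $\wind(x,y)$ is odd and
antisymmetric, and regular permutations preserve it.

Let $x_1,x_2,x_3$ be distinct such points, with median $o$. Let $n_i$ be the same
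count for the arc from $o$ to $x_i$, with $n_i=0$ if $x_i=o$. Order the directions
at $o$ linearly, putting upward directions before downward ones, and ordering the
bundle (if any) by its labels. Then
\[
\wind(x_i,x_j)=n_j-n_i+t_{ij}.
\]
Here $t_{ij}=0$ if $o\in\{x_i,x_j\}$. Otherwise $t_{ij}$ is $+1$ or $-1$ according
as the direction of $x_i$ precedes or follows that of $x_j$. In all cases
$t_{12}+t_{23}+t_{31}=\pm1$. Therefore
\[
\wind(x_1,x_3)\ge\wind(x_1,x_2)+\wind(x_2,x_3)-1,
\]
and the relation $\wind(x,y)>0$ is a $\Gamma$--invariant total order $x\prec y$.

The action of $\Gamma$ on this ordered set is faithful. Well--order the set so that
the point $2\in\R$ comes first. Call $\gamma\ne1$ positive if $x\prec\gamma x$ for
the first point $x$ that it moves. This defines a left--order. For
$\ell\in L\setminus\{1\}$, the arc from $2$ to $\ell(2)$ descends to $\alpha$, has a
cusp with labels $1$ and $\ell$, and ascends. So $\ell$ is positive exactly when
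$1<\ell$.
\end{proof}

\subsection{Finite generation and simplicity}

\begin{lem}\label{lem:restrict}
Let $I$ be a dyadic interval. Let $\eta^\pm=f_\pm\eps^\pm f_\pm^{-1}$, where
$f_\pm\in F'$ maps $\pm[3/2,2]$ into the interior of $I$.
\begin{enumerate}
\item The group $\form{F_I,\eta^\pm(P)}$ contains the restriction to $I$ of each
$F'$--conjugate of each $\eps^\pm(p)$. It also contains every decoration at a single
vertex of $(\pm\OO)\cap I$ whose value is the restriction of an element of $\WW$.
\item We have $S_I=\form{F_I,\eta^+(P),\eta^-(P)}$. In particular, $S_I$ is finitely
generated.
\item The stabilizer in $S$ of a dyadic point $q$ is $S_{<q}\times S_{>q}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\eta$ be $\eta^+$ or $\eta^-$, and let $V$ be the closure of the set of
vertices that it decorates. This is a countable compact set with no dyadic points.
For a dyadic interval $J\subset I$, choose $f\in F_I$ that is the identity on $J$
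and satisfies $f(V\setminus J)\cap V=\varnothing$. This is done by compressing the
parts of $V$ on either side of $J$ into gaps of $V$. Then
\[
[\eta(p),f\eta(p')f^{-1}]=\eta([p,p'])|_J.
\]
Since $P$ is perfect, $\form{F_I,\eta(P)}$ contains $\eta(P)|_J$.

For $g\in F'$, the restriction of $g\eta(p)g^{-1}$ to $I$ is trivial or equals
$g(\eta(p)|_J)g^{-1}$ for such a $J$. Here $g$ may be replaced by an element of
$F_I$ that agrees with it on $V\cap J$. This proves the first assertion. For the
second, take $J$ to contain just one decorated vertex, and use the transitivity of
$F_I$ on $(\pm\OO)\cap I$.

(2) and (3). Every element of $S$ is the product of an element of $F'$ and a
decoration, and the decoration is a product of $F'$--conjugates of encoder letters.
Restriction of decorations is a homomorphism, so both claims follow from (1).
\end{proof}

\begin{lem}\label{lem:A}
The following are true.
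\begin{enumerate}
\item The group $A$ is generated by the patches, and so is perfect.
\item The group $\WW$ is the direct product of $A$ and the group of decorations at
the single vertex $\alpha$ that lie in $S$. All its functions take values in $A$.
\item An element of $S$ fixing $\alpha$ has the form $y\psi$, with $y\in S_{<q}$ for
some $q<\alpha$ and $\psi\in\WW$.
\item The groups $B_q^\pm$ are finitely generated.
\item For each side branch of $X$, the copy of $A$ acting on it lies in $\Gamma$,
and is conjugate in $\Gamma$ to $A$ or to $\rho A\rho$. Both cases occur for side
branches inside $U$, and the copies on such branches lie in $A$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This follows from Lemmas~\ref{lem:Fgen} and~\ref{lem:restrict}(2).

(2) The values of $\lambda_i(p)$ lie in $A$. The functions attached to the rays
starting at $1$ and at $z$, with the same patch $\theta$, differ by the function
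equal to $\theta(p)$ at $1$ and trivial elsewhere. So $A\le\WW$ by (1). Hence $\WW$
is the product of $A$ and the restrictions of its functions to $L\setminus\{1\}$.
These restrictions are exactly the values at $\alpha$ of decorations in $S$, and
they lie in $S$ by Lemma~\ref{lem:restrict}(1).

(3) The $F'$--part of the element is the identity near $\alpha$. The decorated
vertices can accumulate only at points of $\pm F\xi$. So we may cut the element at
dyadic points just below and just above $\alpha$, and apply (2).

(4) We claim that $B_0^+=\form{S_{[0,2]},L}$. By (2), the right hand side contains
the copy of $A$ on a side branch at $\alpha$, and hence contains $A$. So it contains
$S_{>0}=\form{S_{[0,2]},S_{>3/2}}$. If $f\in F'$ and $f\alpha>0$, write $f=f'f''$
with $f'\in S_{>0}$ and $f''\alpha=\alpha$. By (3), $f''Lf''^{-1}\le\form{\WW,L}$,
which is contained in the right hand side. This proves the claim, and
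Lemma~\ref{lem:restrict}(2) applies.

(5) For a vertex $v$ of the line, choose $f\in F'\rtimes\form\rho$ with
$f\alpha=v$. The copy of $A$ on $vgU$ is $(fg)A(fg)^{-1}$. It lies in $S$ by (2),
and in $A$ if $v>\alpha$. It is $\Gamma$--conjugate to $A$ if $v$ is forward, and to
$\rho A\rho$ if $v$ is backward. Deeper side branches follow by induction.
\end{proof}

\begin{prop}\label{prop:simple}
The group $\Gamma$ is simple.
\end{prop}

\begin{proof}
Let $N$ be a normal subgroup, and let $1\ne\gamma\in N$. Since $\gamma$ is regular,
it moves some vertex $v$. Choose a side branch $Y$ at $v$ with $\gamma v\notin Y$
and $v\notin\gamma Y$. Then $Y\cap\gamma Y=\varnothing$. For $x,y\in\Gamma$
supported in $Y$, we get $[x,y]=[[x,\gamma],y]\in N$. By Lemma~\ref{lem:A}(1) and
(5), $N$ contains $A$ or $\rho A\rho$, and hence both. The group $A$ contains
conjugates of $L$, of $\eps^\pm(P)$ and of each $F_I$. So $N=\Gamma$.
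\end{proof}

\section{A presentation from the chain}\label{sec:presentation}

\begin{prop}\label{prop:presentation}
The group $\Gamma$ is the quotient of the amalgam
$B_2^-*_{S_{[-2,2]}}B_{-2}^+$ by the relations $[B_0^-,B_0^+]=1$.
\end{prop}

\begin{proof}
Let $\tilde\Gamma$ be this quotient. It maps onto $\Gamma$, both factors embed in
it, and $\rho$ acts on it by exchanging the factors. Conjugating by $F_{[-2,2]}$
shows that $B_{-1}^-$ and $B_{-1}^+$ commute in $\tilde\Gamma$.

\begin{claim}
The subgroup $\form{S_{<1},B_{-1}^+}$ of $\tilde\Gamma$ maps isomorphically onto
$\form{S,L}$.
\end{claim}

Surjectivity is clear. Given a word in $S_{<1}$ and $B_{-1}^+$, choose $f\in F'$
supported in $(-\infty,-1]$ that conjugates its letters from $S_{<1}$ into
$S_{[-2,1]}$. This $f$ commutes with $B_{-1}^+$. So the word is conjugate into
$B_{-2}^+$, which embeds in $\Gamma$. This proves the claim.

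We thus regard $\form{S,L}$ and its reflection as subgroups of $\tilde\Gamma$. They
generate $\tilde\Gamma$ and contain the same copy $\form{S_{<1},S_{>-1}}$ of $S$.
Conjugating by $F'$ shows that $B_q^-$ and $B_q^+$ commute for every dyadic $q$. Put
\[
F^*=F'\rtimes\form\rho,\qquad \Gamma^*=\tilde\Gamma\rtimes\form\rho,\qquad
H=(B_0^-\times B_0^+)\rtimes\form\rho\le\Gamma^*.
\]
The group $H$ acts faithfully on $X$. Let $X^\circ$ be the set of points of $X$
whose last coordinate is dyadic. It suffices to construct a $\Gamma^*$--equivariant
map $\chi\colon X^\circ\to\Gamma^*/H$ with $\chi(0)=H$. Indeed, an element acting
trivially on $X$ then lies in $H$, and so is trivial.

For $f\in F^*$, $g\in L\setminus\{1\}$ and $u\in U\cap X^\circ$, define
\[
\chi(f(0))=fH,\qquad \chi\bigl(f(\alpha)\,g\,u\bigr)=fg\,\chi(u).
\]

\begin{claim}\label{cl:fix}
The map $\chi$ is well defined and $F^*$--equivariant. The group $B_q^-$ fixes
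$\chi(x)$ if $x$ lies over $[q,\infty)$, and $B_q^+$ fixes $\chi(x)$ if $x$ lies
over $(-\infty,q]$.
\end{claim}

We use induction on the length of the sequence $x$. For points of the line, the
claim is immediate. Suppose that it holds for $u\in U$. For $g\in L$ we then have
\begin{equation}\label{eq:pass}
y\,g\chi(u)=g\chi(u)\quad(y\in B_q^-,\ q<\alpha),\qquad
\psi\,g\chi(u)=g\,\psi(g)\chi(u)\quad(\psi\in\WW).
\end{equation}
The first identity holds because $y$ commutes with $L$. For the second,
Lemma~\ref{lem:A}(2) writes $g^{-1}\psi g$ as the product of $\psi(g)\in A$ and a
decoration at $\alpha$. This decoration lies in $B_q^-$ for every $q>\alpha$, and so
fixes $\chi(u)$.

Let $g\ne1$. By Lemma~\ref{lem:A}(3) and \eqref{eq:pass}, the stabilizer of $\alpha$
in $F^*$, which lies in $F'$, fixes $g\chi(u)$. So $\chi$ is well defined and
$F^*$--equivariant at the points $vgu$. For the last assertion we may then assume
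that $v=\alpha$. In this case it follows from \eqref{eq:pass}, since $B_q^+\le A$
for $q>\alpha$, and elements of $A$ have trivial value at $g$. This proves the
claim.

The map $\chi$ is $L$--equivariant on the cone at $\alpha$ by definition. Outside
the cone, $L$ fixes $x$, and it fixes $\chi(x)$ by Claim~\ref{cl:fix}.

It remains to treat $y=\eps^\pm(p)$. If $x$ lies on the line, then $y$ fixes
$\chi(x)$ by Lemma~\ref{lem:restrict}(3) and Claim~\ref{cl:fix}. Let
$x=f(\alpha)gu$, and let $a\in A$ be the permutation that $y$ induces on the side
branch $f(\alpha)gU$. Applying Lemma~\ref{lem:A}(3) to $f^{-1}yf$, and then
\eqref{eq:pass}, we get
\[
y\chi(x)=fg\,a\chi(u),\qquad\text{whereas}\qquad \chi(yx)=fg\,\chi(au).
\]
So we need $a\chi(u)=\chi(au)$. This follows by the induction used in
Lemma~\ref{lem:defined}. For $\eps^-$, the element $a$ is a product of elements of
$F'$, of $L$ and of $\eps^\pm(P)$, applied at smaller depth. For $\eps^+$, it is a
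product of elements of $F'$, of $L$ and of $\eps^-(P)$, and of at most one letter
$\eps^+(p)$, which is applied at smaller height.
\end{proof}

\section{The word problem}\label{sec:word}

\subsection{Reduction of words}
For a word $w=x_n\cdots x_1$, let $w_j\in F$ be the product of the $F$--letters in
$x_j\cdots x_1$. We say that $w$ is \emph{rooted at} $v\in\OO$ if $w_n(v)=v$, and
$w_j(v)<\alpha$ whenever $x_j$ is an $L$--letter. Such a word preserves $U_v$. The
words $\theta(p)$ and $[h]^{\pm1}$ are rooted at $\alpha$, and so is any product of
words rooted at $\alpha$.

For $k\ge-1$, consider the hypothesis
\begin{equation}\tag{$\mathrm H_k$}
\varphi(r)\text{ acts trivially on }X_k\text{ for every }r\in R_e.
\end{equation}
It implies that $\varphi$ defines a homomorphism $D\to\Sym(X_k)$. Indeed, the
defining relations of $D$ with index $e$ hold by assumption. Those with index
$e'\ne e$ hold because $f_1^{e'}I_0$ and $f_1^eJ_0$ are disjoint. In particular,
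under $(\mathrm H_k)$,
\begin{equation}\label{eq:telescope}
[h'][h]^{-1}=[h'h^{-1}]\quad\text{on }X_k,\text{ for all }h,h'\in E.
\end{equation}

\begin{lem}\label{lem:reduce}
There is an algorithm that, given $e$ and a word $w$ rooted at $v$, either rejects
$w$ or returns a finite list of words that are rooted at $\alpha$ and have weight
less than $\wt(w)$. It has the following properties.
\begin{enumerate}
\item If $w$ is rejected, then $w$ acts nontrivially on $U_v$.
\item Suppose that $w$ is not rejected, that $(\mathrm H_k)$ holds, and that the
listed words are trivial on $U\cap X_k$. Then $w$ is trivial on $U_v\cap X_k$. If
$w$ involves only $F$--letters and letters $\eps^-(p)$, then $w$ is trivial on
$U_v\cap X_{k+1}$.
\item If $(\mathrm H_k)$ holds for all $k$ and $w$ is trivial on $U_v$, then the
listed words are trivial on $U$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: the line.} Let $v^*$ be the least of the points $w_j^{-1}(\alpha)$ for
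which $x_j$ is an $L$--letter, with $v^*=\infty$ if there are none. Then $v<v^*$. No
$L$--letter moves the successive images of a point $q\le v^*$ of the line, so these
images are the points $w_j(q)$. Reject unless $w_n$ is the identity on $(v,v^*)$. It
remains to examine the side branches at vertices in $(v,v^*)$, and the cone at
$v^*$.

\smallskip
\emph{Step 2: vertices below $v^*$.} The side branches at a vertex $y\in(v,v^*)$ are
carried along by the $F$--letters. They are altered only by letters
$x_j=\eps^\pm(p)$ with $w_j(y)=\pm v_i$, which apply $\lambda_i(p)$. Record these
pairs $(i,p)$ in order, and merge consecutive pairs with the same index by
multiplying in $P$. We call the resulting pairs the \emph{visits} of $y$.

Only finitely many vertices need to be inspected. Each map $w_{j'}w_j^{-1}$ is
either the identity near $\pm\xi$, or sends a neighborhood of $\pm\xi$ off the set
$\{\pm v_i\}_i$. Also $w_j^{-1}(\pm\xi)\notin\{v,v^*\}$. So we can compute $i_0$
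with the following property. For $i\ge i_0$, whether $w_j^{-1}(\pm v_i)$ lies in
$(v,v^*)$ does not depend on $i$. If it does lie there, then it has at most one
visit $(i,p)$, and $p$ does not depend on $i$. It thus suffices to inspect the
vertices $w_j^{-1}(\pm v_i)$ with $i\le i_0$.

If $y$ has exactly one visit $(i,p)$, reject unless $p=1$. This is correct because
the nontrivial values of $\lambda_i(p)$ are conjugates of $\theta_i(p)$, the set
$\ell_i\Sigma_i$ is infinite, and patches are injective. If $y$ has at least two
visits, then \eqref{eq:far} gives
\begin{equation}\label{eq:pay}
\sum_{\text{visits }(i,p)}c_i<\wt(w).
\end{equation}
We treat such vertices in Step 4.

\smallskip
\emph{Step 3: the cone at $v^*$.} Suppose that $v^*<\infty$. Let $y_1,\ldots,y_m$ be
the $L$--letters $x_j$ with $w_j(v^*)=\alpha$, in order. A cyclic permutation of $w$
has the form
\[
b_my_m\cdots b_1y_1,
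\]
where each $b_j$ is rooted at $\alpha$. Its action on the cone at $\alpha$ is
conjugate to that of $w$ on the cone at $v^*$, by a map that preserves depth. Reject
unless $y_m\cdots y_1=1$ in $L$.

The word $b_j$ acts on $\{1\}\times U$ as itself. On the side branches at $\alpha$,
it acts through the visits of $\alpha$ under $b_j$, defined as in Step 2. By
\eqref{eq:far}, the numbers $c_i$ of these visits sum to at most $\wt(b_j)$.

\smallskip
\emph{Step 4: individual branches.} We use the notation of Step 3. For a vertex from
Step 2, we take $m=1$, $y_1=1$ and $b_1=w$, and we omit the label $g=1$.

Fix $g\in L$, and put $g_j=y_j\cdots y_1g$. The branch labelled $g$ is mapped to
itself. The induced permutation of $U$ is a product of factors $[h]^{-1}t\,[h]$,
each with an associated element $\ell\in L$. For $j=1,\ldots,m$ in turn, they are as
follows.
\begin{itemize}
\item If $g_j=1$, there is one factor, with $t=b_j$ and $h=\ell=1$.
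\item If $g_j\ne1$, there is a factor for each visit $(i,p)$ in $b_j$ with
$\ell_i^{-1}g_j\in\Sigma_i$. It has $t=\theta_i(p)$, $\ell=\ell_i$ and
$h=\ell_i^{-1}g_j$.
\end{itemize}
Call a factor \emph{twisted} if it comes from a visit with $\Sigma_i=E$. For an
untwisted factor, $[h]$ is empty and $\|h\|\le1$.

If there are no factors, there is nothing to check. Otherwise, denote their data by
$(t_s,h_s,\ell^{(s)})$ for $1\le s\le N$, and read $s$ modulo $N$. Conjugation by
$[h_1]$ turns the product into
\[
d_Nt_N\cdots d_1t_1,\qquad\text{where }d_s=[h_{s+1}][h_s]^{-1}.
\]
Whenever the factors $s$ and $s+1$ are both twisted, replace $d_s$ by
$[h_{s+1}h_s^{-1}]$. Call the resulting word $w(g)$. It is rooted at $\alpha$. By
\eqref{eq:telescope}, the replacement does not change the action on $X_k$ if
$(\mathrm H_k)$ holds.

In every case we now have $\wt(d_s)\le C(\|h_{s+1}h_s^{-1}\|+1)$. Indeed, if one of
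the two factors is untwisted, then the element $h$ of the other satisfies
$\|h\|\le\|h_{s+1}h_s^{-1}\|+1$. Moreover, since $y_m\cdots y_1=1$,
\[
h_{s+1}h_s^{-1}=(\ell^{(s+1)})^{-1}\,m_s\,\ell^{(s)},
\]
where the $m_s$ are products over disjoint cyclic stretches of $y_1,\ldots,y_m$.
Therefore
\[
\wt(w(g))\le\sum_{s}\bigl(\wt(t_s)+2C\|\ell^{(s)}\|+C\bigr)+C\sum_s\|m_s\|.
\]
A visit contributes at most $c_i$ to the first sum, and a factor $b_j$ contributes
$\wt(b_j)+C$. For a vertex from Step 2, all $m_s$ are trivial, and \eqref{eq:pay}
gives $\wt(w(g))<\wt(w)$. In the situation of Step 3, each $j$ contributes either
$b_j$ or some of its visits, but never both. Hence
\[
\wt(w(g))\le\sum_j\wt(b_j)+2Cm<\sum_j\wt(b_j)+3Cm=\wt(w).
\]

The list of factors is determined by which of the finitely many cells
\[
(y_j\cdots y_1)^{-1}\{1\},\qquad (y_j\cdots y_1)^{-1}\ell_i\Sigma_i
\]
contain $g$. So is the word $w(g)$. This is clear if all factors are twisted, since
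the elements $h_{s+1}h_s^{-1}$ do not depend on $g$, and it is clear if none are. If
both kinds occur, then the cells determine $g$ itself, by Lemma~\ref{lem:cells}. By
the same lemma, we can compute a finite list containing exactly the words $w(g)$.

The algorithm returns the union of these lists. Properties (1) and (3) and the first
part of (2) follow from the construction. If $w$ involves only $F$--letters and
letters $\eps^-(p)$, then $v^*=\infty$, and only backward vertices have visits. A
point of $X_{k+1}$ in a side branch at such a vertex corresponds to a point of
$U\cap X_k$. This gives the second part of (2).
\end{proof}

\subsection{The fixed point}

\begin{prop}\label{prop:fixed}
There is an $e$ for which $R_e$ is exactly the kernel of
$\varphi\colon\Phi\to\Gamma$. For this $e$, the substitution $\varphi$ defines a
homomorphism $D\to A$.
\end{prop}

\begin{proof}
Call a rooted word \emph{accepted} if the algorithm of Lemma~\ref{lem:reduce} does
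not reject it and all the words that it lists are accepted. Since weights decrease,
acceptance is decidable, uniformly in $e$. By Kleene's recursion
theorem~\cite[\S11.2]{Rogers}, there is an $e$ such that
\[
R_e=\{r\in\Phi\mid \varphi(r),\text{ rooted at }\alpha,
\text{ is accepted for the parameter }e\}.
\]

We prove $(\mathrm H_k)$ for this $e$ by induction on $k$. The case $k=-1$ is
vacuous. Assume $(\mathrm H_k)$. By Lemma~\ref{lem:reduce}(2) and induction on
weight, every accepted word rooted at $\alpha$ is trivial on $U\cap X_k$. For
$r\in R_e$, the word $\varphi(r)$ is accepted, is supported in $U$, and involves
only $F$--letters and letters $\eps^-(p)$. So the second part of
Lemma~\ref{lem:reduce}(2) gives $(\mathrm H_{k+1})$.

Thus $R_e\subset\ker\varphi$, and $\varphi$ defines a homomorphism on $D$.
Conversely, by Lemma~\ref{lem:reduce}(1) and (3) and induction on weight, every word
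that is rooted at $\alpha$ and trivial on $U$ is accepted. So
$\ker\varphi\subset R_e$.
\end{proof}

\section{Finite presentability}\label{sec:fp}

We fix $e$ as in Proposition~\ref{prop:fixed}, and put
$Q=\varphi(\Phi)=\form{F_{I_0},\theta_0(P)}$.

\begin{lem}\label{lem:central}
There are a finitely presented group $M$ and a homomorphism $M\to\Gamma$ which maps
some subgroup of $M$ onto $Q$ with central kernel.
\end{lem}

\begin{proof}
Let $Q^*\le A$ be generated by the patches in $\Theta_0$. It is finitely generated
and perfect, and it contains $\varphi(D)$. For $x\in Q^*$, define a function on $L$
by
\[
\sigma(x)(h)=\varphi(\pi h)^{-1}\,x\,\varphi(\pi h)\quad(h\in E),\qquad
\sigma(x)(h)=1\quad(h\notin E).
\]
For $\theta\in\Theta_0$, the function $\sigma(\theta(p))$ is one of the
$\lambda_i(p)$. So $\sigma$ is a homomorphism $Q^*\to\WW\le\Gamma$. For $x,y\in Q^*$
and $h\in E\le L$, we have
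\begin{equation}\label{eq:rope}
\sigma(x)\,y\,\sigma(x)^{-1}=xyx^{-1},\qquad
h\,\sigma(x)\,h^{-1}=\sigma\bigl(\varphi(\pi h)\,x\,\varphi(\pi h)^{-1}\bigr).
\end{equation}

Let $\Psi$ be a finitely generated free group mapping onto $Q^*$, whose basis
includes the basis of $\Phi$ and symbols for $f_1$ and $f_2$. Let $\Psi^\sigma$ be a
second copy of $\Psi$, with elements written $x^\sigma$. Let $\Xi$ be the free group
on the generators of $D$, and lift $\varphi$ in the obvious way to
$\hat\varphi\colon\Xi\to\Psi$. The preimage $\Xi_0\le\Xi$ of $\pi(E)$ has finite
index, and so is finitely generated and free. Choose a homomorphism
$j\colon\Xi_0\to E$ that lifts $\Xi_0\to\pi(E)$.

Let $M$ be the quotient of $K*\Psi*\Psi^\sigma$ by the following relations, each
imposed on finite generating sets:
\begin{enumerate}
\item each generator of $\Psi$ equals a product of commutators in $\Psi$, chosen so
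that the equality holds in $Q^*$;
\item $[\Phi,f_2\Phi f_2^{-1}]=1$;
\item $x^{-1}x^\sigma$ commutes with $\Psi$, for generators $x$ of $\Psi$;
\item $(\hat\varphi(s)^\sigma)^{-1}j(s)$ commutes with $\Psi^\sigma$, for generators
$s$ of $\Xi_0$;
\item $\ker\pi$ commutes with $\Psi^\sigma$.
\end{enumerate}
The group $M$ is finitely presented. By \eqref{eq:rope}, it maps to $\Gamma$ with
$x^\sigma\mapsto\sigma(x)$. We use bars for images in $M$.

By (3), every $x^\sigma$ acts on $\bar\Psi$ as conjugation by $x$. By (4), for every
$s\in\Xi_0$, the element $j(s)$ acts on $\bar\Psi^\sigma$ as conjugation by
$\hat\varphi(s)^\sigma$.

Let $r\in R_{e,n}$, and let
$s=[\kappa,\mu^e\tau^nr\tau^{-n}\mu^{-e}]\in\Xi_0$. Since $s$ is trivial in $D$, we
have $j(s)\in\ker\pi$. By (5), $\hat\varphi(s)^\sigma$ is central in
$\bar\Psi^\sigma$. Hence $\hat\varphi(s)$ is central in $\bar\Psi/Z(\bar\Psi)$. As
$\bar\Psi$ is perfect by (1), Gr\"un's lemma shows that
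\[
\hat\varphi(s)=f_1^e\,[f_2,r]\,f_1^{-e}
\]
is central in $\bar\Psi$. So $f_2rf_2^{-1}r^{-1}$ commutes with $\bar\Phi$, and by
(2), so does $r$. Since $R_e$ is the whole kernel of $\Phi\to Q$, the kernel of
$\bar\Phi\to Q$ is central.
\end{proof}

\begin{lem}\label{lem:factor}
The inclusion $A\to\Gamma$ factors through a finitely presented group.
\end{lem}

\begin{proof}
Put $W=\form{\WW,L}$. We first show that $H_2(A;\Z)\to H_2(W;\Z)$ is zero. Write
$\iota$ for the inclusion of $A$ in $W$. For $a\in A$, let $\Delta(a)$ be the
function equal to $a$ on $\{z^n\mid n\ge0\}$ and trivial elsewhere. It lies in $\WW$
by Lemma~\ref{lem:A}(1). We have
\[
\Delta(a)=\iota(a)\cdot z\Delta(a)z^{-1},
\]
and the groups $\iota(A)$ and $z\Delta(A)z^{-1}$ commute. Since $A$ is perfect, the
K\"unneth formula gives $\Delta_*=\iota_*+\Delta_*$ on $H_2(A;\Z)$. So $\iota_*=0$.
By perfectness again, every central extension of $W$ splits over $A$.

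We have $W\le B_0^+$, and $B_0^+$ is conjugate to $B_2^+\le A$. By
Lemma~\ref{lem:restrict}(1), the group $Q$ contains the copy of $A$ on a side branch
at a backward vertex in $I_0$. So some $\gamma\in\Gamma\rtimes\form\rho$ conjugates
$W$ into $Q$. The central extension of $Q$ in Lemma~\ref{lem:central} therefore
splits over $\gamma A\gamma^{-1}$. Thus the inclusion of $\gamma A\gamma^{-1}$ in
$\Gamma$ factors through $M$, and we conjugate back by $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (2)$\Rightarrow$(1) is Kuznetsov's theorem, together with the fact
that subgroups inherit left--orders.

Assume (1), and construct $\Gamma\ge L\ge G$ with the parameter $e$ of
Proposition~\ref{prop:fixed}. The group $\Gamma$ is simple by
Proposition~\ref{prop:simple}. Every left--order on $G$ extends to $\Gamma$, by
Lemma~\ref{lem:L} and Proposition~\ref{prop:order}.

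Both $B_2^-$ and $B_{-2}^+$ are conjugate into $A$ within $\Gamma\rtimes\form\rho$.
By Lemma~\ref{lem:factor}, their inclusions in $\Gamma$ factor through finitely
presented groups $M^-$ and $M^+$. Let $\Gamma_1$ be the quotient of $M^-*M^+$ in
which the two images of $S_{[-2,2]}$ are identified, and the images of $B_0^-$ and
$B_0^+$ commute. These three groups are finitely generated, by
Lemmas~\ref{lem:restrict} and~\ref{lem:A}. So $\Gamma_1$ is finitely presented.

The maps $M^\pm\to\Gamma$ induce a homomorphism $\Gamma_1\to\Gamma$.
Proposition~\ref{prop:presentation} provides a homomorphism $\Gamma\to\Gamma_1$, and
the composition $\Gamma\to\Gamma_1\to\Gamma$ is the identity. Thus $\Gamma$ is a
retract of a finitely presented group, and so is finitely presented.
\end{proof}

Corollary~\ref{cor:line} follows, because countable left--orderable groups are
exactly the countable subgroups of $\Homeo^+(\R)$. For
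Corollary~\ref{cor:noncomputable}, take $G$ to be one of Darbinyan's groups. Since
$\Gamma$ has solvable word problem, a left--order on $\Gamma$ with recursively
enumerable positive cone would be computable. It would then restrict to a computable
left--order on $G$, which is impossible.

\end{document}
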